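\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\II}{\mathrm{II}}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\sub}[1]{\medskip\noindent{\it #1}\smallskip}

\title{Pluriclosed flow of bi-Hermitian metrics\\ on hyperbolic Inoue surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the long time behaviour of the pluriclosed flow of toric bi-Hermitian metrics on every hyperbolic Inoue surface. The surface stretches into a cycle of necks, each of which contains a global spherical shell and runs through all the steady solitons of diagonal Hopf surfaces. Rescaled by $\sqrt t\,\log t$, it converges to a circle whose length is read off from the rational curves. Initial metrics without local symmetry are not treated.
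\end{abstract}

\section{Introduction}

A compact Riemannian four-manifold $(M,g)$ is called bi-Hermitian if it carries two orthogonal complex structures $J_+$, $J_-$ which give the same orientation and are not everywhere equal up to sign. When $b_1(M)$ is odd and the two Lee forms are opposite and coclosed, the structure is called twisted generalized K\"ahler. Up to a conformal factor this happens exactly when the locus $J_+=\pm J_-$ has two components \cite[Prop.~2.1]{fp16}. By the work of Fujiki and Pontecorvo \cite{fp10,fp16}, the minimal surfaces with $b_2>0$ which occur are parabolic and hyperbolic Inoue surfaces, and every hyperbolic Inoue surface does occur.

Such a metric is pluriclosed, so it can be evolved by the pluriclosed flow of Streets and Tian \cite{st10}
\be\label{pcf} \partial_t\omega=-\rho_B^{1,1}, \ee
where $\rho_B$ is the Ricci form of the Bismut connection. The flow preserves generalized K\"ahler geometry \cite{st12}, and a main reason for introducing it was to geometrize the surfaces of class VII$_0^+$. These carry no compact soliton \cite{st19}. Streets expects instead that the flow has complete steady solitons as pointed limits \cite{st18}. A proof that all surfaces in VII$_0^+$ are Kato surfaces has recently been announced \cite{oa26}, but this does not tell what the flow does on them.

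The limit is understood for locally homogeneous metrics on surfaces \cite{bo16} and on Bismut-flat backgrounds \cite{gjs23}. The result closest to ours is due to Streets and Ustinovskiy \cite{su21}: on a diagonal Hopf surface, generalized K\"ahler metrics of odd type with a three-dimensional symmetry group flow to the steady soliton found in \cite{st19}. We know of no earlier description of the geometry which the flow produces on a surface in VII$_0^+$.

\medskip
In this work we give such a description for all hyperbolic Inoue surfaces $S$, see Theorem \ref{main}. The initial metric is any twisted generalized K\"ahler metric which is {\it toric}, meaning that it shares the local symmetries of $S$. These metrics depend on a function of two variables, and the areas of the rational curves can be prescribed at will. Let $n$ be the number of curves of $S$ whose lifts to the universal cover have self-intersection $\le-3$. After multiplying the initial metric by a constant, the following happens as $t\to\infty$.
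\begin{itemize}
\item The surface becomes a cycle of $n$ necks $S^3\times$interval, each of length about $\sqrt t\,\log t$. The necks carry almost all of the volume, which is asymptotic to $2\pi^4n\sqrt{2t}$.
\item Each neck contains a global spherical shell, on which the metric approaches the round cylinder.
\item At a point chosen at random with respect to the volume, the metric is close to the universal cover of a Hopf soliton. The soliton is not unique. Its parameter $\lambda$ runs from $0$ to $\infty$ along each neck, with the distribution $\log\lambda\,d\lambda/(\pi^2\sqrt\lambda\,(\lambda-1))$ on every surface and for every initial metric.
\end{itemize}

Our starting point is the observation of Apostolov, Streets and Ustinovskiy \cite{asu22}, made on toric Fano manifolds, that the toric generalized K\"ahler--Ricci flow is a K\"ahler--Ricci flow in other coordinates. On $S$ there are two such K\"ahler charts, each missing one cycle of curves, and their moment polygons move against each other. All estimates come from the maximum principle. The main ones are a sharp gradient bound (Lemma \ref{grad}) and a function which forces this bound to become an equality along the necks (Lemma \ref{section}).

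\section{Hyperbolic Inoue surfaces and toric bi-Hermitian metrics}

We recall the toric construction of these surfaces \cite{in77}, \cite[\S\S1.6, 4.1]{od88}. Let $N$ be a lattice of rank two, $V=N\otimes\R$, and let $\gamma\in SL(N)$ have eigenvalues $\alpha>1$ and $\alpha^{-1}$. Choose coordinates $a=(a_I,a_{II})$ on $V$ which diagonalize $\gamma$ and such that $[a,b]=a_Ib_{II}-a_{II}b_I$ is unimodular on $N$. Put
$$H=\{a_I>0\},\qquad C_\pm=\{a_I>0,\ \pm a_{II}>0\}.$$
The cones are dual to each other, with $[w,v]>0$ for $w\in C_-$ and $v\in C_+$. Let $\Sigma_\pm$ be the set of lattice points on the boundary of the convex hull of $C_\pm\cap N$. The letter $v$ will denote elements of $\Sigma_+$, and $w$ elements of $\Sigma_-$. Consecutive elements of $\Sigma_\pm$ form a basis of $N$ and satisfy $u_{i-1}+u_{i+1}=a_{u_i}u_i$ with $a_{u_i}\ge2$. We call $u$ a {\it vertex} if $a_u\ge3$.

On $V\times V/2\pi N$ we use the holomorphic coordinate $z=y/2+i\varphi$. The universal cover $\tilde S$ is the union of $\{y\in H\}$ and of toric curves $D_u$, $u\in\Sigma_+\cup\Sigma_-$, with $D_u^2=-a_u$. They form two chains $D_\pm$. Consecutive $u_1,u_2$ give a chart $Z_j=e^{-z^j}$, where $z=z^1u_1+z^2u_2$ and $D_{u_j}=\{Z_j=0\}$; we set $s_j=|Z_j|^2=e^{-y^j}$. Then $S=\tilde S/\gamma$, and every hyperbolic Inoue surface is obtained in this way. The torus $\TT=V/2\pi N$ acts on $\tilde S$ but not on $S$.

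We will use the classical duality between the two convex hulls. If $v$ is a vertex, the lattice points $w\in C_-$ with $[w,v]=1$ fill an edge of the other hull, of length $a_v-2$, and symmetrically for $w$. Call two vertices $(w,v)$ {\it adjacent} if $[w,v]=1$. Each vertex belongs to two adjacent pairs, so modulo $\gamma$ there are $n$ vertices and $n$ adjacent pairs. For an adjacent pair there is a sign $\epsilon$ with
\be\label{sign} w+\epsilon v\in\Sigma_-,\qquad v-\epsilon w\in\Sigma_+ .\ee

\sub{Toric metrics}

A twisted generalized K\"ahler structure $(g,J_\pm)$ on $S$, with $J_+$ the given complex structure, will be called {\it toric} if its lift to $\tilde S$ is $\TT$-invariant and the reflection $\varphi\mapsto-\varphi$ preserves $g$ and reverses $J_\pm$. A Hermitian metric with these symmetries has the form
\be\label{metric} g=\tfrac12h(dy,dy)+2h(d\varphi,d\varphi)\ee
for a Riemannian metric $h$ on $H$. It is smooth on the curves if and only if in each chart
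\be\label{smooth} h_{jj}=s_jf_j,\qquad h_{12}=s_1s_2f_{12},\ee
with $f_j>0$ and $f_{12}$ smooth functions of $s_1,s_2$. The next statement is a version, with two cycles, of the description of toric generalized K\"ahler metrics in \cite{bl19}.

\begin{Proposition}\label{toric}
Up to a constant factor in $g$ and the sign of $J_-$, toric structures are given by the smooth metrics {\rm(\ref{metric})} for which there are $\gamma$-equivariant maps $\xi,\mu:H\to V$, with $\xi+\mu=y$, such that:
\begin{enumerate}
\item[\rm(T1)] $h(X,Y)=-[D\mu\,X,D\xi\,Y]$ for all $X,Y\in V$;
\item[\rm(T2)] $\mu$ extends smoothly across $D_+$, with $[\mu,v]$ equal to a constant $c_v$ on $D_v$, and $\xi$ extends smoothly across $D_-$, with $[w,\xi]$ equal to a constant $c_w$ on $D_w$.
\end{enumerate}
Moreover $[\mu,v]>c_v>0$ and $[w,\xi]>c_w>0$ on $H$. Such a structure will be called normalized.
\end{Proposition}
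\pf By symmetry and integrability, $J_-$ has a holomorphic coordinate $y^-/2+i\varphi$ with $y^-:H\to V$. Adding a constant makes $y^-$ equivariant. Since $J_-$ is orthogonal and positively oriented, $Dy^-$ is an $h$-rotation, by an angle $\vartheta$ whose cosine is smooth on $S$. The bivector $[J_+,J_-]g^{-1}$ is a constant multiple of $(\sin\vartheta/\sqrt{\det h})\,\mathrm{Re}(\partial_{z^1}\wedge\partial_{z^2})$. It is the real part of a holomorphic bivector \cite{agg99,hi06}, so $\sin\vartheta/\sqrt{\det h}$ is a non-zero constant. Thus $J_-=\pm J_+$ precisely on the curves. By \cite[Remark 1.1, Prop.~2.1]{fp16} we may assume that $J_-=\pm J_+$ on $D_\pm$.

Put $\xi=(y+y^-)/2$ and $\mu=(y-y^-)/2$. Then $D\xi$ and $D\mu$ are $\cos\frac\vartheta2$ and $\sin\frac\vartheta2$ times two rotations which differ by a right angle. After scaling $g$, (T1) therefore holds up to sign and $\det h=\sin^2\frac\vartheta2\cos^2\frac\vartheta2$. It follows that
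$$-[D\mu\,X,Y]=\pm h(X,Y)-\sin^2\tfrac\vartheta2\,[X,Y].$$
Near $D_+$ the function $\sin^2\frac\vartheta2$ is divisible by $s_1s_2$. By (\ref{smooth}), $\partial\mu/\partial y^j$ is then divisible by $s_j$, and $[\partial\mu/\partial y^2,v_1]$ by $s_1s_2$. This gives (T2) on $D_+$, and $D_-$ is similar. The derivative of $[\mu,v]$ along the ray $y+\R_+v$, which ends on $D_v$, is $\mp h(v,v)$. The lower sign would give $[\mu,v]<c_v$ on $H$, whereas $[\mu,v]\to+\infty$ at $D_-$. So (T1) holds and $[\mu,v]>c_v$. In the same way $[w,\xi]>c_w$. The area of $D_{u_i}$ is $2\pi(a_{u_i}c_{u_i}-c_{u_{i-1}}-c_{u_{i+1}})>0$, and at a minimum of the periodic sequence $c_{u_i}$ this forces $c_{u_i}>0$.

Conversely, (T1) implies that $y^-=\xi-\mu$ has $\det Dy^-=1$ and $h(X,X)=\frac12[Dy^-X,X]$. Hence $Dy^-$ is an $h$-rotation. The resulting $J_-$ has the smooth holomorphic coordinates $Z_je^{\mu^j}$ near $D_+$ and $\bar Z_je^{\xi^j}$ near $D_-$, and equals $\pm J_+$ on $D_\pm$. The metric is pluriclosed, because $h$ is the symmetrized derivative of the $1$-form $-[\mu,\cdot]$. So the structure is twisted generalized K\"ahler by \cite[Prop.~2.1]{fp16}.\qed

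The reflection $a_{II}\mapsto-a_{II}$ exchanges the roles of $(\xi,\Sigma_+)$ and $(\mu,\Sigma_-)$. We will often prove only one of two symmetric statements.

\begin{Proposition}\label{exist}
Every hyperbolic Inoue surface has normalized toric structures, with arbitrary positive areas of the rational curves.
\end{Proposition}
\pf The intersection matrix of $S$ is negative definite, so the areas determine periodic constants $c_u>0$. They define convex polygons $P=\{[\mu,v]\ge c_v\ \forall v\}\subset C_-$ and $Q=\{[w,\xi]\ge c_w\ \forall w\}\subset C_+$. As in Guillemin's construction \cite{gu94}, take a smooth non-increasing function $\chi$ with $\chi(p)=-\log p$ for small $p$ and $\chi(p)=0$ for $p\ge1$. On the interior of $Q$ set
$$M(\xi)=(1/\xi_{II},-1/\xi_I)+\sum_w\chi([w,\xi]-c_w)\,w .$$
The form $-[dM,d\xi]$ is symmetric and positive, so $M$ is an injective local diffeomorphism into $C_-$. It is also proper. Indeed, if $M(\xi)$ is bounded then the numbers $[w,\xi]-c_w$ stay away from $0$, so $[M(\xi),\xi]$ is bounded; and then $\xi$ is bounded if $M(\xi)$ stays in a compact subset of $C_-$. Thus $M$ is a diffeomorphism onto $C_-$, and on the interior of $P$ we define
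$$\xi(\mu)=M^{-1}(\mu)+\sum_v\chi([\mu,v]-c_v)\,v,\qquad y=\mu+\xi(\mu)\in H .$$
Again $h=-[d\mu,d\xi]=-[d\mu,dy]$ is symmetric and positive, so $\mu\mapsto y$ is an injective local diffeomorphism.

Near $\partial P$ the functions $s_j$ are smooth positive multiples of $p_j=[\mu,v_j]-c_{v_j}$, and $(p_1,p_2)\mapsto(s_1,s_2)$ is a local diffeomorphism up to the boundary. Since $h_{jl}=\frac12(s_j\partial_{s_j}p_l+s_l\partial_{s_l}p_j)$, we get (\ref{smooth}) and (T2) on $D_+$. Outside a subset of $P$ which is compact modulo $\gamma$ we have $\mu=M(\xi)$, with $\xi$ in a collar of $\partial Q$. There the same argument applies to $D_-$. So $y$ extends to a local homeomorphism from a compact annulus to $S/\TT$ which respects the boundaries, and it is therefore onto.\qed

\section{The flow in two K\"ahler charts}

Let $g_t$, $0\le t<T$, be the maximal solution of (\ref{pcf}) starting at a normalized toric metric. A point of finite order of $\TT$ is fixed by a power of $\gamma$, so it acts on a finite cover of $S$. Uniqueness of the flow on these covers, and on $S$ for the reflection, shows that $g_t$ keeps the form (\ref{metric}).

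On $\TT$-invariant functions the heat operator of the Chern Laplacian is
$$L=\partial_t-h^{jl}\partial_j\partial_l,\qquad \partial_j=\partial/\partial y^j .$$
We write $\langle\nabla f,\nabla f'\rangle=h^{jl}\partial_jf\,\partial_lf'$, so that $L(ff')=fLf'+f'Lf-2\langle\nabla f,\nabla f'\rangle$.

The maximum principle will be applied to functions which are smooth off the curves and only locally bounded above near them. This is allowed: one adds a small multiple of $\log\|s\|^2-Ct$, where $s$ is the section defining the curves, and lets the multiple tend to zero.

\begin{Lemma}\label{pres}
Each $g_t$ is a normalized toric metric, with $L\xi=L\mu=0$ and with constants $c_u+t$ in {\rm(T2)}.
\end{Lemma}
\pf In our coordinates (\ref{pcf}) reads
$$\partial_th_{jl}=\partial_j\partial_l\log\det h-\partial_j\tau_l-\partial_l\tau_j,\qquad \tau_j=h^{ab}(\partial_jh_{ab}-\partial_ah_{jb}),$$
where $\tau$ is the torsion $1$-form. Evolve $a=-[\mu,\cdot]$ by $\partial_ta_j=\partial_j\log\det h-2\tau_j$, and put $\xi=y-\mu$. Then $h_{jl}=\frac12(\partial_ja_l+\partial_la_j)$ at all times. Substituting this in the right hand side gives $La=0$. By (\ref{smooth}), $\partial_ta$ is smooth on $\tilde S$ and $\partial_ta(u)=-1$ on $D_u$. This proves (T2), and also (T1) for $X=Y$.

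It remains to see that the right hand side of (T1) stays symmetric. We use the argument by which mean curvature flow preserves Lagrangian submanifolds, cf.\ \cite{sm96}. The map $(\xi,\mu)$ is a spacelike immersion in $V\oplus V$, with the quadratic form $-[\mu,\xi]$, and its induced metric is $h$. Up to a tangential motion it moves by mean curvature, and $L$ is the heat operator of this flow. For an oriented orthonormal frame $e_1,e_2$, the Codazzi equation gives
$$L(e_1\wedge e_2)=-|\II|^2e_1\wedge e_2-2\sum_j\II_{j1}\wedge\II_{j2},$$
where $|\II|^2\ge0$ is the norm of the second fundamental form, whose values lie in the negative definite normal plane. The $2$-form $B=[d\mu\wedge d\xi]$ is an eigenvector of the Hodge star, so it has the same absolute value on the tangent and the normal plane. For $f=B(e_1,e_2)$ we obtain $\big|Lf+|\II|^2f\big|\le|\II|^2|f|$, hence $fLf\le0$. By (T2), $f=O(\sqrt{\det h})$ near the curves. Since $f$ is $\gamma$-invariant and vanishes at $t=0$, it vanishes identically.\qed

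We now set
$$p_v=[\mu,v]-c_v-t\ge0,\qquad q_w=[w,\xi]-c_w-t\ge0,\qquad Lp_v=Lq_w=-1 .$$
These inequalities define convex polygons $P(t)\subset C_-$ and $Q(t)\subset C_+$, with edges $\mu(D_v)$ and $\xi(D_w)$.

Fix a norm on $V$. On a compact time interval we have the following elementary information. In a chart at $D_+$,
\be\label{near} \xi=y^1v_1+y^2v_2+O(1),\qquad\mu=O(1),\qquad|\nabla y^j|^2=O(e^{y^j}),\ee
and symmetrically at $D_-$. On a compact subset of $\tilde S$ the directions of $\xi$ and $\mu$ stay away from the boundary of the cones. Hence
\be\label{far}\begin{array}{l}\mbox{applying $\gamma^m$ to this set multiplies $|\xi|$ and $|\mu|$ by at least $c\,\alpha^{|m|}$,}\\ \mbox{and multiplies $|\nabla\xi|$ and $|\nabla\mu|$ by at most $C\alpha^{|m|}$.}\end{array}\ee

\sub{The K\"ahler charts}

Since $-[d\mu,d\xi]=-[d\mu,dy]$ is positive, $\xi$ is injective. It is proper by (\ref{near}) and (\ref{far}), so it maps $H$ diffeomorphically onto the interior of $Q(t)$. Write $h=k(d\xi,d\xi)$. As quadratic forms on $V$ we have $k=h/\cos^2\frac\vartheta2$, and $\det k=\tan^2\frac\vartheta2$. Therefore
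\be\label{gk} g=\tfrac12k(d\xi,d\xi)+\frac{2k(d\varphi,d\varphi)}{1+\det k},\qquad
d\mathrm{vol}=\frac{\det k}{1+\det k}\,d\xi\,d\varphi=\frac{d\mu\,d\varphi}{1+\det k}.\ee
By (T1), $d[\mu,X]=-k(X,d\xi)$. So $k$ is a Hessian, and
\be\label{orth} |\nabla[\mu,X]|^2=k(X,X),\qquad\langle\nabla[\mu,X],\nabla[Y,\xi]\rangle=-[Y,X].\ee

Let $\zeta=\xi/2+i\varphi$. The functions $W_j=e^{-\zeta^j}=Z_je^{\mu^j/2}$ are smooth coordinates near $D_+$. In the complex structure they define, $\omega^+=i\,k_{jl}\,d\zeta^j\wedge d\bar\zeta^l$ is a K\"ahler metric on $\tilde S\setminus D_-$. In the coordinates $\xi$ we have $L=\partial_t-k^{jl}\partial_j\partial_l$, and $L\mu=0$ becomes $\partial_tk_{jl}=\partial_j\partial_l\log\det k$. Thus, as in \cite{asu22}, $\omega^+$ {\it solves the K\"ahler--Ricci flow}. Using $\mu$ instead of $\xi$ gives a second solution $\omega^-$ on $\tilde S\setminus D_+$. We draw two consequences.

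First, let $\ell$ be a non-zero linear function of $\xi$ or of $\mu$. Then $|\nabla\ell|$ is the $\omega^+$-norm of a holomorphic $1$-form or vector field, and the parabolic Schwarz lemma computation gives
\be\label{sub} L\log|\nabla\ell|^2\le0 .\ee

Second, we can use the interior estimates of \cite{sw12}: a K\"ahler--Ricci flow on a ball times an interval which is uniformly equivalent to a fixed metric has all derivatives bounded on a smaller ball, away from the initial time. Such bounds pass to $(g,J_+)$. Indeed $k_{jl}$ and $(k\,d\varphi)_j$ are obtained by contracting the metric with the generators of $\TT$, and $\det k\cdot k(d\varphi,d\varphi)$ is polynomial in them. This controls $g$ by (\ref{gk}). The $J_+$-holomorphic coordinates $W_je^{-\mu^j/2}$ have Jacobian $e^{-\mu^1-\mu^2}(1+\det k)$, and $d\mu$ is controlled by $\omega^+$. This controls $J_+$.

\sub{Two global estimates}

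\begin{Lemma}\label{grad}
There is $b_0$ such that, with $b=b_0e^{-2t}$, each of the functions $p=p_v$ and $p=q_w$ satisfies
$$|\nabla p|^2\le\Lambda:=(e^p-1)\big(1+b(1-e^{-p})\big).$$
\end{Lemma}
\pf Take $p=p_v$. Near $D_v$ we have $|\nabla p|^2=k(v,v)=p(1+O(p))$. The ratio $|\nabla p|^2/\Lambda$ is bounded near $D_-$, by (\ref{near}) and $[w,v]\ge1$. It tends to $0$ at infinity in $\tilde S$ by (\ref{far}). So it is at most $1$ at $t=0$ if $b_0$ is large, and one $b_0$ serves for all $v$ by periodicity. Now $(\log\Lambda)_{pp}<0$, and a direct computation gives
$$(\log\Lambda)_t-(\log\Lambda)_p-\Lambda(\log\Lambda)_{pp}=\frac{(1-e^{-p})(\dot b+2b+2b^2)}{1+b(1-e^{-p})}\ge0 .$$
Hence $L\log\Lambda\ge0$ wherever $|\nabla p|^2\ge\Lambda$. We conclude by (\ref{sub}) and the maximum principle.\qed

Our cut-off functions are of the form
$$G=[\mu-\mu_0,\xi-\xi_0],\qquad \mu_0=\mu_*+tw_0\in P(t),\quad\xi_0=\xi_*+tv_0\in Q(t),$$
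with $w_0\in C_-$ and $v_0\in C_+\cup\{0\}$. By (T1),
\be\label{LG} LG=4-[w_0,\xi-\xi_0]-[\mu-\mu_0,v_0].\ee
Call $D_v$ {\it tight} if $[\mu_*,v]=c_v$, and $D_w$ tight if $[w,\xi_*]=c_w$. We will always have $[w_0,v]\ge1$ for all $v$. We will also have either $[w,v_0]\ge1$ for all $w$, or $T<\infty$ with $v_0=0$ and $\xi_*$ in the interior of $Q(T)$.

\begin{Lemma}\label{cut}
Suppose that $LG$ and $Lf$ are bounded above on $[0,T)$. Suppose there is $\kappa$ such that on every compact time interval:
\begin{enumerate}
\item $f\le\kappa(|\xi|+|\mu|)$ outside a compact subset of $\tilde S$;
\item near each point of a curve, $f\le\kappa\sum|u|\,y^u+O(1)$, the sum being over the curves $D_u$ through the point which are not tight.
\end{enumerate}
Then $f+KG\le C(1+t)$ for some constants $K>0$ and $C$.
\end{Lemma}
\pf We have $[\mu_0,\xi]+[\mu,\xi_0]\ge2c(|\xi|+|\mu|)$ with $c$ independent of $t$. The function $[\mu,\xi]$ is $\gamma$-invariant, so it is $o(|\xi|+|\mu|)$ at infinity by (\ref{near}) and (\ref{far}). Thus $G\le-c(|\xi|+|\mu|)$ outside a compact set. Near $D_+$ we have $G=-\sum_jp_{v_j}(\mu_0)\,y^j+O(1)$. Here $p_v(\mu_0)\ge0$ always, and $p_v(\mu_0)\ge c'|v|$ if $D_v$ is not tight, with $c'>0$ independent of $v$ and $t$. The same holds near $D_-$. For large $K$, the function $f+KG$ is therefore bounded above near the curves and tends to $-\infty$ at infinity. The maximum principle applies.\qed

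\begin{Proposition}\label{immortal} The flow exists for all time.\end{Proposition}
\pf Suppose $T<\infty$. Let $v_1,v_2$ be consecutive, let $\mu_0(t)$ be the corresponding corner of $P(t)$, and let $\xi_0=\xi_*$ be an interior point of $Q(T)$. Then $LG$ is bounded above, and the tight curves are $D_{v_1}$ and $D_{v_2}$. By (\ref{near}), (\ref{far}) and (\ref{sub}), Lemma \ref{cut} applies to
$$\log|\nabla\xi^j|^2-\xi^j\qquad\mbox{and}\qquad\log|\nabla p_{v_j}|^2+\xi^j .$$
On the polydisc $\{\xi^1\ge\xi_*^1,\ \xi^2\ge\xi^2_*\}$ we have $G=\sum p_{v_j}(\xi^j-\xi^j_*)\ge0$. So $k^{jj}\le Ce^{\xi^j}$ and $k_{jj}\le Ce^{-\xi^j}$ there, which says that $\omega^+$ is uniformly equivalent to the Euclidean metric in $W_1,W_2$.

For any $\delta>0$, the part of the chart where $q_w\ge\delta/2$ at time $T$, for all $w$, is compact modulo $\gamma$. It is covered by the interiors of such polydiscs. So for $t$ near $T$ the curvature and torsion of $g_t$, with all their derivatives, are bounded where all $q_w\ge\delta$. By symmetry they are also bounded where all $p_v\ge\delta$. By (\ref{orth}) we have $|\nabla p_v||\nabla q_w|\ge1$, and Lemma \ref{grad} then shows that these two sets cover $\tilde S$ when $\delta$ is small. But at a finite maximal time the Chern curvature, the torsion or its first derivative must blow up \cite[Theorem 1.2]{st10}.\qed

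\section{Necks}

For each adjacent pair $(w,v)$ choose, equivariantly, an interior point $\mu_*$ of the edge $\mu(D_v)$ of $P(0)$ and an interior point $\xi_*$ of the edge $\xi(D_w)$ of $Q(0)$. Write $p=p_v$ and $q=q_w$. With $\epsilon$ as in (\ref{sign}), define $x$ and $\eta$ by
$$\mu=\mu_*+(t+p)w+\epsilon xv,\qquad \xi=\xi_*+(t+q)v-\epsilon\eta w .$$
The functions $x,\eta$ are smooth across $D_v$ and $D_w$, away from the nodes. By (\ref{near}) and (\ref{far}), $|x|+|\eta|$ is proper on the complement of the other curves. We have $h=-dp\,dq-dx\,d\eta$, and by (\ref{orth})
$$Lx=L\eta=0,\qquad\langle\nabla x,\nabla\eta\rangle=\langle\nabla p,\nabla q\rangle=-1 .$$

From now on $t$ is large. Take for $(w_0,v_0)$ the pairs $(w,v)$, $(w+\epsilon v,v)$ and $(w,v-\epsilon w)$. In each case $[w_0,v_0]=1$, so (\ref{LG}) gives $LG=O(1)-q_{w_0}-p_{v_0}\le C$. Lemma \ref{cut} with $f=0$ yields, on all of $\tilde S$,
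\be\label{three} pq+x\eta\le Ct,\qquad pq+(x-t)\eta\le Ct,\qquad pq+x(\eta-t)\le Ct .\ee
In particular
\be\label{low} x\ge-C\ \mbox{ if }\ \eta\le t/2,\qquad\quad \eta\ge-C\ \mbox{ if }\ x\le t/2 .\ee

The cross-section of the neck will be measured by
$$E_1=q+\log(1-e^{-p}),\qquad E_2=p+\log(1-e^{-q}),\qquad E=E_1+E_2 .$$
Both $E_1$ and $E_2$ have the sign of $1-e^{-p}-e^{-q}$. Put $A=|\nabla p|^2/(e^p-1)$ and $A'=|\nabla q|^2/(e^q-1)$. Lemma \ref{grad} gives
\be\label{LE} LE_1=\frac{A-1}{1-e^{-p}}\le b,\qquad LE_2=\frac{A'-1}{1-e^{-q}}\le b .\ee

Let $\mathcal R$ be the space-time region $\{|x|\le t/2,\ |\eta|\le t/2\}$. Its time slices are compact. By (\ref{three}) and (\ref{low}), $|x\eta|$ and $pq$ are $O(t)$ on $\mathcal R$. Now apply Lemma \ref{cut} with $G=pq+x\eta$, whose tight curves are $D_v$ and $D_w$, to each of the four functions below. We get the rough bounds
\be\label{rough} E_1,\quad E_2,\quad\log|\nabla x|^2,\quad\log|\nabla\eta|^2\ \le\ Ct\qquad\mbox{on }\mathcal R .\ee

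In the next two lemmas and in the proof of Proposition \ref{neck} we add a constant to $x$ and $\eta$, so that $x,\eta\ge1$ on $\mathcal R$. This does not affect the bounds $|x\eta|\le Ct$ and (\ref{rough}), nor the conclusion of the proposition.

\begin{Lemma}\label{barrier}
On $\mathcal R$ we have $|x\eta-2t|\le C(x+\eta)$. For each integer $m\ge2$ there are $\delta,a>0$ and a function $\Psi$ on $\mathcal R_m=\mathcal R\cap\{x+\eta\le\delta t\}$ such that
$$L\Psi\ge-\frac at\,\Psi,\qquad C^{-1}\Psi\le t\Big(\frac{x+\eta}t\Big)^m\le C\Psi .$$
\end{Lemma}
\pf We have $L(x\eta-2t)=0=L(x+\eta)$. The first inequality holds on an initial slice, and also on the lateral boundary of $\mathcal R$, where $x+\eta\ge t/2$. So it holds on $\mathcal R$.

Put $u=x\eta/t-2$, and choose $\delta<1/4$ so that $|u|\le1/(2m)$ on $\mathcal R_m$. Regard $\Phi=x^m(1-mu)$ as a function of $x,\eta,t$. Then $\Phi_t\ge0$, $\Phi_{\eta\eta}=0$, and
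$$\Phi_{xx}=-mx^{m-2}\big(3m+1+m(m+1)u\big)\le0 .$$
Therefore $L\Phi\ge2\Phi_{x\eta}=-2m(m+1)x^m/t\ge-4m(m+1)\Phi/t$. We take $\Psi=t^{1-m}(x^m+\eta^m)(1-mu)$.\qed

Note that $\Psi\ge ct$ on the lateral boundary of $\mathcal R_m$. Also $\Psi\ge ct^{1-m/2}$ on all of $\mathcal R_m$, because $x\eta\ge t$ there.

\begin{Lemma}\label{section} On $\mathcal R_m$ we have $E\le C\Psi$.\end{Lemma}
\pf Consider the function
$$F=(2+p)E_1+(2+q)E_2+b\,pq ,$$
which is bounded near $D_v$ and $D_w$. Since $\langle\nabla p,\nabla E_1\rangle=A-1$, (\ref{LE}) gives
$$L\big((2+p)E_1\big)=-E_1+(p+2e^{-p})LE_1\le-E_1+b(2+p).$$
Together with $L(pq)=2-p-q$ and $\dot b<0$, this yields
\be\label{LF} LF\le-E+6b .\ee

Next we compare $F$ with $E$, assuming $b\le1$. We always have $pq=pE_1-p\log(1-e^{-p})\le pE_1+1$. So $F\le b$ where $E\le0$. Where $E\ge0$, put $d=1-e^{-p}-e^{-q}\ge0$. Then $E_1\le de^q$, $E_2\ge d/(1-e^{-q})$ and $-\log(1-e^{-q})\le e^{-q}/(1-e^{-q})$. Hence
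$$pE_1=E_1E_2-E_1\log(1-e^{-q})\le E_1E_2+E_2 .$$
With the symmetric inequality we find
\be\label{FE} 2E\le F\le4E+E^2+b\qquad\mbox{where }E\ge0 .\ee
Finally $E_1\le q$ and $E_2\le p$, so $F\le Ct$ on $\mathcal R$ by (\ref{rough}).

Fix a large initial time. Choose $M\ge1$ so that $F\le M\Psi$ on the parabolic boundary of $\mathcal R_m$. At a point where $F>M\Psi$, the number $b$ is exponentially small compared with $F$. There (\ref{FE}) and $F\le Ct$ give $E\ge cF/\sqrt t$, as one sees by separating the cases $E\le\sqrt t$ and $E\ge\sqrt t$. By (\ref{LF}),
$$L(F-M\Psi)\le-\frac{cF}{\sqrt t}+6b+\frac{aF}t<0$$
at such a point. So $F\le M\Psi$ on $\mathcal R_m$, and the lemma follows from (\ref{FE}).\qed

For $0<\sigma<1/8$ we define the {\it neck} of $(w,v)$ and the function $\lambda$ on it by
$$\mathcal N_t=\{t^\sigma\le\eta\le t^{1-\sigma}\}\subset\tilde S,\qquad\lambda=2t/\eta^2 .$$
The points $\xi_*+tv$ and $\xi_*+t(v-\epsilon w)$ lie on the edge $q=0$ of $Q(t)$. So $\xi$ maps the neck onto a full half-strip $0\le q\le\infty$, and $\mathcal N_t$ is the product of an interval and $S^3$. Write $e^{-q}=\sin^2r$ with $0\le r\le\pi/2$, and $\varphi=\varphi_1v+\varphi_2w$.

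\begin{Proposition}\label{neck}
Uniformly on $\mathcal N_t$ as $t\to\infty$, we have $E_1,E_2\to0$, $x\eta/2t\to1$ and
\begin{eqnarray}
k(d\xi,d\xi)&=&(1+o(1))\Big(\frac{dq^2}{e^q-1}+\lambda\,d\eta^2\Big),\label{kneck}\\
g_t&=&(1+o(1))\Big(t\,\frac{d\eta^2}{\eta^2}+2dr^2+2\,\frac{\sin^2\!r\,d\varphi_1^2+\lambda\cos^2\!r\,d\varphi_2^2}{\cos^2r+\lambda\sin^2r}\Big),\label{gneck}
\end{eqnarray}
in the sense of quadratic forms.
\end{Proposition}
\pf By (\ref{three}) and (\ref{low}), the neck lies in $\mathcal R$ and $x+\eta\le Ct^{1-\sigma}$ on it. Take $m>1/\sigma$. Then $\mathcal N_t\subset\mathcal R_m$ and $\Psi\to0$ on $\mathcal N_t$. Lemma \ref{barrier} gives $x\eta/2t\to1$. Moreover
$$1\le|\nabla p|^2|\nabla q|^2=AA'e^E,\qquad A,A'\le1+b,\qquad E\le C\Psi .$$
So $E\to0$, and $A$, $A'$ and $|\nabla p||\nabla q|$ tend to $1$.

Fix $s$ large. On $\mathcal R_m\cap\{t>s\}$ consider
$$f=\log\frac{2(t-s)|\nabla x|^2}{x^2}-M\Big(\frac ts\Big)^a\Psi .$$
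By (\ref{sub}), $Lf\le(t-s)^{-1}-2|\nabla x|^2/x^2$, which is negative where $f>0$. By (\ref{rough}), $f\le0$ on the lateral boundary if $M$ is large, independently of $s$. Also $f\to-\infty$ as $t\to s$. Hence $f\le0$. Taking for $s$ an arbitrarily small fixed fraction of $t$, we get $|\nabla x|^2\le(1+o(1))x^2/2t$ on $\mathcal N_t$. The same holds for $\eta$. Since $|\nabla x||\nabla\eta|\ge1$, both bounds are asymptotic equalities. In particular $k(w,w)=|\nabla x|^2=(1+o(1))\lambda$.

Finally $k(v,v)=|\nabla p|^2$ and $|\nabla q|^2=k(w,w)/\det k$. So $|\nabla p||\nabla q|\to1$ says that $v$ and $w$ become $k$-orthogonal, and then $A'\to1$ gives $k(v,v)=(1+o(1))/(e^q-1)$. This is (\ref{kneck}), and (\ref{gneck}) follows from (\ref{gk}).\qed

\sub{The complement of the necks}

The half-strip of $(w,v)$ makes a small angle with the ray $\R_+v$, and the two half-strips with the same $v$ lie on opposite sides of this ray. So for large $t$ the necks of distinct pairs are disjoint. They project to $n$ disjoint embedded necks in $S$.

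The half-strips cut $Q(t)$ into a chain of pieces, one for each vertex. Between the two necks of $v$ we have $|[v,\xi]|\le t^\sigma+C$. Between the two necks of $w$, both functions $\eta$ exceed $t^{1-\sigma}$. By (\ref{three}) both functions $x$ are then at most $Ct^\sigma$. Their sum is bounded, since the signs $\epsilon$ are opposite, and so $|[w,\mu]|\le Ct^\sigma$. Thus the pieces are contained in the compact sets
$$\mathcal J_v=\{|[v,\xi]|\le t^{2\sigma}\},\qquad\mathcal J_w=\{|[w,\mu]|\le t^{2\sigma}\}.$$
The boundary of each of these sets lies in its two necks.

\begin{Lemma}\label{junction}
For every vertex $u$ we have $\mathrm{Vol}\,\mathcal J_u=O(t^{4\sigma})$ and $\mathrm{diam}\,\mathcal J_u\le C\sigma\sqrt t\log t+O(\sqrt t)$, with $C$ independent of $\sigma$.
\end{Lemma}
\pf We treat $\mathcal J_v$. Let $w_i=w+iv$, $0\le i\le l$, be the edge dual to $v$, so that $(w,v)$ has sign $\epsilon=1$ and $(w_l,v)$ has sign $-1$. The set $\mathcal J_v$ meets only $D_v$ and the curves $D_{w_i}$. Put $\rho=\min_iq_{w_i}$. On $\mathcal J_v$ the functions $q_{w_i}$ differ by $O(t^{2\sigma})$. We claim that on $\mathcal J_v$
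\be\label{pb}\begin{array}{ll}
p\le Ct+C\log^+(1/\rho)&\mbox{for all }\rho,\\
p\le Ct/\rho&\mbox{for }\rho\ge C,\\
p\le2\exp(C't^{2\sigma}-\rho)&\mbox{for }\rho\ge C't^{2\sigma}+1 .
\end{array}\ee

For the first bound, take $f=p+\sum_i\log(1-e^{-q_{w_i}})$. It is bounded above near the curves, satisfies $Lf\le C$ by (\ref{LE}), and is at most $1$ on the lateral boundary by Proposition \ref{neck}. So $f\le Ct$.

For the third, $LE_1\le b$, and $E_1\le Ct^{2\sigma}$ on the lateral boundary by Proposition \ref{neck}. So $E_1\le C't^{2\sigma}$ on $\mathcal J_v$.

For the second we may assume $[v,\xi]\ge0$, the other case being the same with $w_l$ in place of $w$. Then $\eta\ge-C$. The function $x$ of the pair $(w_l,v)$ equals $-x+l(t+p)+O(1)$. So (\ref{low}) for the two pairs gives
\be\label{xb} -C\le x\le C(t+p).\ee
Hence $x\eta\ge-C(t+p)$, and (\ref{three}) gives $p(q-C)\le Ct$. This proves (\ref{pb}), with $C$ in the second line independent of $\sigma$.

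By (\ref{gk}), the volume of a $\TT$-invariant set is at most $4\pi^2$ times the area of its image under $\xi$, or under $\mu$. The part of $\mathcal J_v$ where $\rho\le C't^{2\sigma}+2\log t$ has $\xi$-area $O(t^{4\sigma})$. On the rest $p\le2t^{-2}$, so its image under $\mu$ lies within $O(t^{-2})$ of an edge of length $O(t)$. This gives the volume bound.

For the diameter, start from any point and move $\xi$ in the direction $v$ until $D_v$ is reached. Along this path $h=-dp\,d\rho$ and $p$ decreases. By Cauchy--Schwarz, the portion $\rho_0\le\rho\le2\rho_0$ has length at most $\sqrt{\rho_0\,p(\rho_0)}$. Summing over dyadic $\rho_0$ and using (\ref{pb}), the total length is at most $C\sigma\sqrt t\log t+O(\sqrt t)$.

On $D_v$ we have $h=-dx\,d\eta$. On the half $[v,\xi]\ge0$ we have $-C\le x\le Ct$ and $x\eta\le Ct$, by (\ref{xb}) and (\ref{three}). The same dyadic sum bounds the length of this half of $D_v\cap\mathcal J_v$, and the other half is similar. So every point is joined to a fixed cross-section of one neck by a path of the stated length. By (\ref{gneck}), all cross-sections have diameter $O(\sqrt t)$.\qed

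\section{Hopf solitons at infinite time}

For $\lambda>0$ introduce coordinates $(\varrho,r)$ on $\C^2\setminus\{0\}$ by $|Z_1|=e^{\lambda\varrho}\sin r$ and $|Z_2|=e^{\varrho}\cos r$, let $\varphi_j=-\arg Z_j$, and set
$$g_\lambda=2\lambda\,d\varrho^2+2dr^2+2\,\frac{\sin^2\!r\,d\varphi_1^2+\lambda\cos^2\!r\,d\varphi_2^2}{\cos^2r+\lambda\sin^2r}.$$
Thus $g_1=2|dZ|^2/|Z|^2$ is the round cylinder. In general $g_\lambda$ is, up to a constant factor, the lift of the steady soliton of \cite{st19} on the Hopf surfaces with multipliers $\beta_1,\beta_2$ satisfying $\log|\beta_1|=\lambda\log|\beta_2|$. It is the metric written down in \cite[\S2]{su21}, the function called $k$ there being $\lambda\sin^2r/(\cos^2r+\lambda\sin^2r)$.

\begin{Theorem}\label{main}
Let $S$ be a hyperbolic Inoue surface and let $n$ be the number of its curves whose lifts to $\tilde S$ have self-intersection $\le-3$. Let $g_0$ be any normalized toric bi-Hermitian metric on $S$. Then the pluriclosed flow $g_t$ exists for all time. As $t\to\infty$, the surface contains $n$ disjoint necks on which {\rm(\ref{gneck})} holds, and:
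\begin{enumerate}
\item $(S,g_t/(t\log^2t))$ converges in the Gromov--Hausdorff sense to a circle of length $n$.
\item $\mathrm{Vol}(S,g_t)=(2\pi^4n+o(1))\sqrt{2t}$, and the complement of the necks has volume $o(\sqrt t)$. The distribution of $\lambda$ with respect to the normalized volume converges to
$$\frac1{\pi^2}\,\frac{\log\lambda}{\sqrt\lambda\,(\lambda-1)}\,d\lambda,\qquad0<\lambda<\infty .$$
\item Let $t_j\to\infty$, and let $o_j$ be points of the necks at time $t_j$ with $\lambda(o_j)\to\lambda_\infty\in(0,\infty)$. Then $(S,J_+,g_{t_j},o_j)$ subconverges in the smooth pointed sense to $(\C^2\setminus\{0\},g_{\lambda_\infty})$. Every $\lambda_\infty$ occurs in every neck.
\item For large $t$, each neck contains a global spherical shell of $S$, on which $g_t$ converges smoothly to the round cylinder.
\end{enumerate}
\end{Theorem}
\pf Existence is Proposition \ref{immortal}, and the necks were constructed in \S4.

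1. By (\ref{gneck}), the function $\sqrt t\log\eta$ has gradient of norm $1+o(1)$ on a neck. Its level sets have diameter $O(\sqrt t)$, and the neck has length $(1-2\sigma+o(1))\sqrt t\log t$. The $n$ necks are joined in a cycle by $n$ pieces whose diameters are bounded in Lemma \ref{junction}. So the rescaled surface is within $C\sigma+o(1)$ of a circle of length $n$, and $\sigma$ is arbitrarily small.

2. The complement of the necks has volume $O(t^{4\sigma})=o(\sqrt t)$ by Lemma \ref{junction}. By (\ref{gk}) and (\ref{kneck}), after integrating over $\TT$ the volume element of a neck is $(1+o(1))\,4\pi^2\lambda\,dq\,d\eta/(e^q-1+\lambda)$. Now
$$\int_0^\infty\frac{\lambda\,dq}{e^q-1+\lambda}=\frac{\lambda\log\lambda}{\lambda-1},\qquad|d\eta|=\frac{\sqrt{2t}\,d\lambda}{2\lambda^{3/2}},\qquad\int_0^\infty\frac{\log\lambda\,d\lambda}{\sqrt\lambda\,(\lambda-1)}=\pi^2 .$$
The range of $\lambda$ is $[2t^{2\sigma-1},2t^{1-2\sigma}]$, which exhausts $(0,\infty)$. The claims follow, as does the last sentence of 3.

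3. Let $\eta_j$ be the value of $\eta$ at $o_j$, so that $\eta_j$ is of order $\sqrt{t_j}$. For any $R$, consider the region $|\eta-\eta_j|\le R$ during the times $t_j-1\le t\le t_j$. On it $\lambda\to\lambda_\infty$ uniformly. In the coordinate $W=e^{-q/2-i\varphi_1}$, (\ref{kneck}) says that $\omega^+$ converges uniformly to the product of the metric $2|dW|^2/(1-|W|^2)$ on the unit disc and a flat cylinder. During our time interval $W$ differs from a fixed holomorphic coordinate by a bounded factor. By \cite{sw12} the convergence at time $t_j$ is therefore smooth on compact subsets. The same holds for $\omega^-$, which covers the missing curve $D_w$.

Next, $dx=-k(w,w)\,d\eta+\epsilon k(w,v)\,dq$, and $k(w,v)=o((e^q-1)^{-1/2})$ is integrable in $q$. Hence $x-x_j=-\lambda_\infty(\eta-\eta_j)+o(1)$, where $x_j$ is the value of $x$ at $o_j$. Also $p=-\log(1-e^{-q})+o(1)$, because $E_2\to0$. The basis $(v,w)$ gives $J_+$-holomorphic coordinates $Z_1,Z_2$, which embed the neck in $\C^2\setminus\{0\}$. Since $y=\xi+\mu$, we can multiply them by constants so that
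$$|Z_1|^2=e^{-q-\epsilon(x-x_j)},\qquad|Z_2|^2=e^{-p+\epsilon(\eta-\eta_j)}.$$
With $\varrho=\epsilon(\eta-\eta_j)/2$, these converge to $e^{2\lambda_\infty\varrho}\sin^2r$ and $e^{2\varrho}\cos^2r$. As explained in \S3, the changes of coordinates from the two K\"ahler charts then converge smoothly. By (\ref{gneck}), $g_{t_j}\to g_{\lambda_\infty}$ smoothly on compact subsets of $\C^2\setminus\{0\}$. The base points stay in a compact set, so a subsequence of them converges.

4. Apply 3 with $\lambda(o_j)=1$. A neighbourhood of the sphere $|Z_1|^2+|Z_2|^2=1$ lies in the neck, so it embeds holomorphically in $S$. The sphere meets the cycle $D_+/\gamma$ in one circle, transversally. A loop going once around this cycle therefore crosses the sphere once, and the sphere does not disconnect $S$.\qed

\begin{Remark}\rm
The area of $D_u$ grows like $2\pi(a_u-2)t$, while the volume of $S$ grows only like $\sqrt t$. In particular the volume of $g_t/t$ tends to zero. So the blow-down of the flow has no non-collapsed limit at any point, not even on the expanding curves.\hfill$\bigtriangleup$
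\end{Remark}

\noindent{\bf Concluding remarks.} Theorem \ref{main} confirms, for these metrics, that the flow on a surface of class VII$_0^+$ produces non-flat steady solitons. It also shows that no single soliton is attached to the surface. Among the leading terms, the only trace of the surface is the integer $n$, and the initial metric enters only through the scale fixed by the normalization.

The theorem has three limitations. The base points in part 3 move with $t$, and we make no claim about limits at a fixed point of $S$. The pieces between the necks are only shown to be negligible, in volume and in diameter. Most importantly, the symmetry of the initial metric is used throughout. We expect the same picture for every pluriclosed metric on a hyperbolic Inoue surface, but we have not proved this. Enoki and intermediate surfaces are not covered either.\hfill$\bigtriangleup$

\end{document}
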